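\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{para}[equation]{}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ad}{ad}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\Zp}{\overline{\mathbb Z}_p}
\newcommand{\cO}{\mathcal O}
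\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}

\begin{document}

\title{Modularity of rational $p$-adic Galois representations over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $p$-adic Galois representation is rational if its Frobenius polynomials have coefficients in one number field. By work of Serre, Waldschmidt and Henniart, abelian rational representations come from algebraic Hecke characters. We prove a two-dimensional analogue for every totally real field and every $p$: an irreducible rational representation with traces of polynomial size comes from a classical Hilbert eigenform, provided that it is pro-modular. We deduce a modularity lifting theorem with no hypothesis from $p$-adic Hodge theory on the lift.
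\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field and let
$$\rho\colon \Gal(\overline F/F)\longrightarrow \GL_n(\Qp)$$
be continuous, semisimple and unramified outside a finite set. Following Serre \cite{Se68}, one calls $\rho$ \emph{rational} if the characteristic polynomials of almost all Frobenius elements have coefficients in a fixed number field. A question going back to \cite{Se68} asks whether such a $\rho$ must come from geometry, or at least belong to a compatible system. It is a counterpart of the Fontaine--Mazur conjecture, with the de Rham condition at $p$ replaced by a condition away from $p$.

For abelian $\rho$ the answer is yes, by the transcendence results of Serre, Waldschmidt and Henniart \cite{Se68,Wa,He}. B\"ockle and Hui \cite{BH} extended this to weak abelian summands of rational representations. Finite ramification matters: Khare, Larsen and Ramakrishna \cite{KLR} constructed pure, infinitely ramified, two-dimensional representations which are rational at a set of primes of density one.

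In this paper we answer the question for two-dimensional representations of totally real fields, under two further hypotheses.

\begin{thm}[Theorem \ref{main}, Corollary \ref{promod}]
Let $F$ be totally real, let $p$ be any prime, and let $\rho$ be two-dimensional, irreducible and rational, with traces of polynomial size. Suppose that $\rho$ is pro-modular, or more generally that it lies on a component of deformation space containing a non-dihedral Hilbert eigenform of weights at least $2$. Then $\rho$ is attached to a classical Hilbert eigenform. In particular, it belongs to a compatible system.
\end{thm}

The condition on the traces (Definition \ref{moderate}) is much weaker than purity. Pro-modularity means that $\rho$ is in the Zariski closure of the modular points. It holds for the representations attached to $p$-adic Hilbert eigenforms, so the theorem is a classicality criterion for such forms. The resulting classical form may have weight one at some places. Combining this with a theorem of Allen \cite{Al19}, we obtain:

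\begin{thm}[Corollary \ref{lifting}]
Let $p\ge7$ and let $\rho$ be rational with traces of polynomial size. Suppose that $\bar\rho$ is modular, has image containing $\SL_2(\F_p)$, and has no nonzero map to $\bar\rho(1)$ locally at any place above $p$. Then $\rho$ is modular.
\end{thm}

The closest earlier results are the classicality theorems of Pan \cite{PaI,PaII} for $F=\Q$ and of Jiang \cite{Ji1,Ji2} for totally real $F$. They assume that $\rho$ is Hodge--Tate or de Rham, and that it has an eigenvector in completed cohomology. We assume neither. For general $F$ and $p$, the second condition is not known to follow from pro-modularity, and much of our work goes into avoiding it.

Our method is arithmetic algebraization, in the tradition of the Borel--Dwork criterion and its extensions by Andr\'e \cite{An} and Bost--Chambert-Loir \cite{BCL}. We form a $q$-series $f$ from the traces of $\rho$. It converges on the whole space uniformizing the Hilbert modular variety, which is the borderline case for such criteria, as in the work of Calegari, Dimitrov and Tang \cite{CDT}. The gain comes from $p$: modulo $p^m$, the series $f$ is a sum of quasimodular forms of weight little more than $m$. This forces $f$ to be algebraic over the quasimodular forms, and the Hecke relations then force it to be quasimodular.

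Section \ref{sec-main} states the results and makes some reductions. Section \ref{sec-quasi} proves a zero estimate modulo $p$ for sums of quasimodular forms of different weights.

In section \ref{sec-approx}, we prove a quantitative form of the density of classical points. Classical eigenvalues have small height, so they cannot cluster on a hypersurface of low multiplicity. A theorem of Izumi and Rees transfers this information to every point of the component, and gives the approximations to $f$.

Section \ref{sec-alg} proves that $f$ is algebraic, and section \ref{sec-mod} deduces the main theorem. Section \ref{sec-ex} gives examples and records what remains open.

\section{Statement of the main results}\label{sec-main}

Let $F$ be totally real of degree $g$, with different $\fd$ and set of real embeddings $\Sigma$. Write $\cO_F^+$ for the set of totally positive integers. A \emph{prime element} is an $\ell\in\cO_F^+$ generating a prime ideal. Fix an isomorphism $\C\cong\Qp$, and let $v$ be the valuation with $v(p)=1$. Let $L\subset\Qp$ be a finite extension of $\Q_p$, which we enlarge freely, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$.

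\subsection{Rational representations and modular points}

All representations are continuous, two-dimensional and unramified outside a finite set $S$ of primes containing those above $p$. We write $\Gal_{F,S}$ for the corresponding Galois group, and use arithmetic Frobenius elements. For $\fn$ prime to $S$, define $a_\rho(\fn)$ by
$$\sum_\fn a_\rho(\fn)\Nm\fn^{-s}=\prod_{\fl\notin S}\det\bigl(1-\rho(\mathrm{Frob}_\fl)\Nm\fl^{-s}\bigr)^{-1}.$$

\begin{defn}\label{moderate}
We call $\rho$ \emph{moderate} if there are a number field $K\subset\Qp$ and an integer $n_0$ such that, for all $\fl\notin S$:
\begin{enumerate}
\item the characteristic polynomial of $\rho(\mathrm{Frob}_\fl)$ lies in $K[X]$;
\item $\Nm\fl^{n_0}a_\rho(\fl)$ is an algebraic integer, all of whose conjugates have absolute value at most $\Nm\fl^{2n_0}$.
\end{enumerate}
\end{defn}

\begin{para}
An \emph{eigenform of weight $(k,k_0)$} is a cuspidal automorphic representation $\pi$ of $\GL_2/F$, holomorphic of weight $k\in\Z_{\ge1}^\Sigma$, with all $k_\sigma\equiv k_0\pmod 2$. It has a Galois representation $\rho_\pi$ \cite{Ca,Ta89,Ja}. We twist $\pi$ so that $\det\rho_\pi$ is $\chi_{\rm cyc}^{k_0-1}$ times a character of finite order, and write $a_\pi=a_{\rho_\pi}$. We call $\pi$ \emph{regular} if all $k_\sigma\ge2$; in that case $\rho_\pi$ is irreducible.

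A representation is \emph{modular} if it is some $\rho_\pi$. This notion is stable under Tate twists. A representation is \emph{dihedral} if it is induced from a quadratic extension.
\end{para}

\begin{lemma}\label{twist}
Let $\rho$ be irreducible and not dihedral, and let $H/F$ be finite abelian. If a semisimple $\rho'$ has the same traces as $\rho$ at almost all primes split in $H$, then $\rho'\cong\rho\otimes\chi$ for a character $\chi$ of $\Gal(H/F)$.
\end{lemma}

\begin{proof}
By Clifford's theorem, $\rho$ remains irreducible over $H$. By Chebotarev's theorem, $\rho$ and $\rho'$ are isomorphic over $H$. Take for $\chi$ the action of $\Gal(H/F)$ on the line of intertwining maps.
\end{proof}

\begin{defn}
Two representations are \emph{connected} if, for some $S$, they lie on a common irreducible component of the space of pseudodeformations of $\Gal_{F,S}$ \cite{Ch}. Equivalently, they are $\Zp$-valued specializations of one continuous two-dimensional pseudorepresentation over a complete Noetherian local $\cO$-algebra which is a domain.

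We call $\rho$ \emph{pro-modular} if, for some $S$, it lies in the Zariski closure of the points attached to Hilbert eigenforms, cuspidal or Eisenstein, of weights at least $2$.
\end{defn}

\subsection{The main theorem and two consequences}

\begin{theorem}\label{main}
Let $\rho$ be irreducible and moderate. Suppose that $\rho$ is connected to $\rho_0=\rho_{\pi_0}\otimes\chi$, where $\pi_0$ is a regular non-dihedral eigenform and $\chi$ is any continuous character. Then $\rho$ is modular.
\end{theorem}

The proof occupies sections \ref{sec-quasi} to \ref{sec-mod}. We will use the abelian theorem \cite{He} in the following form: a semisimple abelian rational representation of a number field is a sum of characters attached to algebraic Hecke characters.

\begin{lemma}\label{dihedral}
An irreducible, totally odd, dihedral, rational representation is modular.
\end{lemma}

\begin{proof}
Suppose it is induced from a character of a quadratic extension $M/F$. Its restriction to $M$ is abelian and rational, so the character is algebraic. If $M$ is a CM field, the automorphic induction is holomorphic, and its weights have a common parity. Otherwise $M$ has a real place, and the character has finite order up to a Tate twist. Oddness then shows that the automorphic induction has parallel weight one.
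\end{proof}

\begin{corollary}\label{promod}
An irreducible, moderate, pro-modular representation is modular.
\end{corollary}

\begin{proof}
Let $Z$ be an irreducible component of the closure of the modular points which contains $\rho$. Modular points are dense in $Z$, so $\rho$ is totally odd. By Lemma \ref{dihedral} we may assume that $\rho$ is not dihedral. The reducible locus is closed. So is the locus induced from each of the finitely many quadratic extensions unramified outside $S$. None of these loci contains $\rho$. Hence $Z$ contains a regular non-dihedral cuspidal point, and Theorem \ref{main} applies.
\end{proof}

\begin{corollary}\label{lifting}
Let $p\ge7$ and let $\rho$ be moderate. Assume that:
\begin{enumerate}
\item the image of $\bar\rho$ contains a conjugate of $\SL_2(\F_p)$;
\item $\bar\rho\cong\bar\rho_\pi$ for a regular $\pi$, with $\rho_\pi$ potentially diagonalizable above $p$;
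\item locally at each place above $p$, there is no nonzero map $\bar\rho\to\bar\rho(1)$.
\end{enumerate}
Then $\rho$ is modular.
\end{corollary}

Given (1), such a $\pi$ exists whenever $\bar\rho$ is modular \cite{BGG}.

\begin{proof}
By (1), the image of $\bar\rho$ over $F(\zeta_p)$ is adequate. Under this condition, (2) and (3), Allen \cite[\S6]{Al19} proves that every irreducible component of the space of deformations of $\bar\rho$ with determinant $\det\rho_\pi$ contains a regular modular point. By (1), such a point is not dihedral. Since $p$ is odd, some twist of $\rho$ is a deformation with that determinant. Now apply Theorem \ref{main}.
\end{proof}

\subsection{Reductions}

\begin{lemma}\label{reduce}
It suffices to prove Theorem \ref{main} under the following assumptions:
\begin{enumerate}
\item $g$ is even and $\rho$ is not dihedral;
\item $\det\rho=\varepsilon\chi_{\rm cyc}^{k_0-1}$, with $\varepsilon$ of finite order and $k_0\ge2$;
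\item $a_\rho(\fn)\in\cO_K$, and its conjugates are bounded by a fixed power of $\Nm\fn$;
\item the family connecting $\rho$ to $\rho_0$ has constant determinant.
\end{enumerate}
\end{lemma}

\begin{proof}
Oddness is constant in an irreducible family, so Lemma \ref{dihedral} settles the dihedral case. If $g$ is odd, take $F'=F(\sqrt r)$ with $r$ a large prime. Restriction to $F'$ does not change the images of $\rho$, $\rho_{\pi_0}$ and $\chi$, and it preserves the hypotheses. If $\rho$ is modular over $F'$, the corresponding eigenform is Galois invariant. It descends to $F$ by \cite{La}, and $\rho$ is a twist of the representation attached to the descent.

The abelian theorem gives the shape of $\det\rho$. A Tate twist then achieves (2) and (3).

For (4), let $A_0$ be the base of the family and $u$ its determinant divided by $\det\rho$. The character $u$ takes values in $1+\fm_{A_0}$ and specializes to $1$ at $\rho$. Since $A_0$ is a domain, $u$ is trivial on torsion and factors through a free $\Z_p$-module of finite rank. It therefore has a square root specializing to $1$ at $\rho$; when $p=2$, we first replace $A_0$ by a finite extension. Twisting the family by $u^{-1/2}$ only changes $\chi$.
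\end{proof}

We make these assumptions from now on. We also assume that $K$ contains all conjugates of $F$ and that $K\subset L$. The letter $C$ denotes positive constants which may change from line to line. They never depend on the parameters $w$, $m$, $W$ below.

\section{Quasimodular forms modulo $p$}\label{sec-quasi}

\subsection{The ring of quasimodular forms}

\begin{para}
Fix a positive integer $N$ divisible by $p$, and let
$$\Gamma=\Gamma_1(N)=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL_2(F): a,d\in1+N\cO_F,\ b\in\fd^{-1},\ c\in N\fd\right\}.$$
It acts on $\mathcal H^\Sigma$, where $\mathcal H$ is the upper half plane. We use multi-index notation, and regard an integer as a parallel vector. Put $q^\xi=e^{2\pi i\Tr(\xi\tau)}$, $\theta_\sigma=\frac1{2\pi i}\partial/\partial\tau_\sigma$ and $\Theta=\prod_\sigma\theta_\sigma$. For $\gamma\in\Gamma$ put
$$j_\gamma=(\sigma(c)\tau_\sigma+\sigma(d))_\sigma,\qquad X_\gamma=\left(\frac{\sigma(c)}{2\pi i\,j_{\gamma,\sigma}}\right)_\sigma.$$
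Subgroups of finite index in $\Gamma$ are Zariski dense in $\SL_2^\Sigma$. Hence:
\begin{itemize}
\item[(D)] for fixed $\tau$, and $\gamma$ ranging over such a subgroup, the points $(j_\gamma,X_\gamma)$ are Zariski dense in $\C^{2g}$.
\end{itemize}
\end{para}

\begin{para}
A holomorphic function $h$ is \emph{quasimodular of weight $k$} if there are finitely many holomorphic $h_J$, $J\in\Z_{\ge0}^\Sigma$, with $j_\gamma^{-k}h(\gamma\tau)=\sum_Jh_J(\tau)X_\gamma^J$ for all $\gamma\in\Gamma$. Since $g\ge2$, Koecher's principle gives an expansion $h=\sum h[\xi]q^\xi$ over $\xi\in\cO_F^+\cup\{0\}$. By (D), forms of different weights are linearly independent.

If $J$ is maximal with $h_J\ne0$, then $h_J$ is a modular form of weight $k-2J$, so $2J\le k$. When all $k_\sigma\le w$, modular forms of weight $k$ span a space of dimension at most $Cw^g$. Quasimodular forms of weight $k$ therefore span a space of dimension at most $Cw^{2g}$.

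Quasimodular forms are closed under products and under $\theta_\sigma$, which adds $2$ to $k_\sigma$. For $\alpha\in\cO_F^+$ set
$$U_\alpha h=\sum h[\alpha\xi]q^\xi,\qquad V_\alpha h=\sum h[\xi]q^{\alpha\xi}.$$
The usual double coset decompositions show that the forms of weight $k$ are preserved by $U_p$. They are also preserved by $T_\ell=U_\ell+\ell^{k-1}V_\ell$, for each prime element $\ell\equiv1\pmod N$.
\end{para}

\begin{para}
Let $\cQ^k$ be the $K$-space of quasimodular forms of weight $k$ whose coefficients lie in $K$ and have bounded denominators. Put
$$\cQ_w=\bigoplus_{0\le k_\sigma\le w}\cQ^k\otimes_KL,\qquad\Lambda_w=\cQ_w\cap\cO[[q]],$$
where $\cO[[q]]$ is the ring of formal series indexed by $\cO_F^+\cup\{0\}$. Then $\Lambda_w$ is free of rank at most $Cw^{3g}$, its reduction embeds in $\F[[q]]$, and $\Lambda_w\Lambda_{w'}\subset\Lambda_{w+w'}$. We write $v(h)=\min_\xi v(h[\xi])$. This is a valuation, because $\F[[q]]$ is a domain.
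\end{para}

\begin{para}\label{gens}
Choose algebraically independent modular forms $\varphi_0,\dots,\varphi_g$ of one parallel weight $\kappa>0$, with rational integer coefficients. They exist by the Baily--Borel theorem and the rationality of spaces of Hilbert modular forms \cite{Sh}. Let
$$\cR=K[\varphi_i,\theta_\sigma\varphi_i],\qquad E_\sigma=\frac{\theta_\sigma\varphi_0}{\kappa\varphi_0}.$$
The generators of $\cR$ have coefficients in $\cO_K$, of polynomial growth in $\Tr\xi$ at every complex place. We have $E_\sigma(\gamma\tau)=j_{\gamma,\sigma}^2(E_\sigma+X_{\gamma,\sigma})$.

The Jacobian of the $\varphi_i/\varphi_0$ is nonzero. So for each $\sigma$, some $u_\sigma=\theta_\sigma(\varphi_i/\varphi_0)$ is nonzero. It is a meromorphic modular form of weight $2$ at $\sigma$ and $0$ elsewhere.
\end{para}

\begin{lemma}\label{indep}
Let $h_{k,J}$ be meromorphic modular forms of weight $k$ for a congruence subgroup. If $\sum h_{k,J}E^J=0$, then all $h_{k,J}$ vanish. In particular, $\cR$ has transcendence degree at least $3g$.
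\end{lemma}

\begin{proof}
Substituting $\gamma\tau$ for $\tau$ gives $\sum h_{k,J}j_\gamma^{k+2J}(E+X_\gamma)^J=0$, and we apply (D). It follows that the $\varphi_i/\varphi_0$ with $i\ge1$, the $u_\sigma$ and the $E_\sigma$ are algebraically independent.
\end{proof}

\subsection{A zero estimate}

Estimates such as Nesterenko's \cite{Ne} hold in characteristic zero. We need one modulo $p$, where forms of different weights satisfy many congruences.

\begin{proposition}\label{zero}
For $w\ge2$, every nonzero $h\in\cQ_w$ has a coefficient with $v(h[\xi])=v(h)$ and $\Tr\xi\le w^C$.
\end{proposition}

\begin{proof}
Order $\cO_F$ by the trace, breaking ties lexicographically in a $\Z$-basis. Let $\cN_w$ be the set of least exponents of the nonzero elements of $\Lambda_w/\varpi$. Then
$$|\cN_w|\le Cw^{3g},\qquad\cN_w+\cN_{w'}\subset\cN_{w+w'},\qquad p\xi\in\cN_w\Rightarrow\xi\in\cN_w,$$
the last because $U_p$ preserves $\Lambda_w$. The image of $\bigcup\cN_w$ in $\cO_F/p$ is a submonoid of a finite group, hence a subgroup. Choose representatives for it in some $\cN_{w_0}$.

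Let $\xi_0\in\cN_w$ have trace $T$. Choosing representatives $\eta_i$ successively, we obtain
$$\xi_{i+1}=(\xi_i+\eta_i)/p\in\cN_{w+(i+1)w_0}.$$
Then $|\Tr\xi_i-p^{-i}T|\le C_0$, with $C_0$ fixed. If $T>C_0Ip^I$, the $2^I$ subset sums of $\xi_1,\dots,\xi_I$ have distinct traces. They all lie in $\cN_{I(w+Iw_0)}$, so
$$2^I\le C\bigl(I(w+Iw_0)\bigr)^{3g}.$$
This fails when $I$ is a sufficiently large multiple of $\log w$. For that $I$ we get $T\le C_0Ip^I\le w^C$.
\end{proof}

\subsection{The action of the weights}

For $z\in1+N(\cO_F\otimes\Z_p)$, let $\langle z\rangle$ act on $\cQ^k\otimes L$ as multiplication by $z^k$. It is a ring automorphism of $\bigcup\cQ_w$. The next lemma is a version of a theorem of Katz on divided congruences \cite{Ka}.

\begin{lemma}\label{isometry}
We have $v(\langle z\rangle h)\ge v(h)$ for all $h\in\cQ_w$.
\end{lemma}

\begin{proof}
Multiplying by $\theta_\sigma\varphi_0$, we may assume that $h[0]=0$. We may also assume that $v(h)=0$. Fix $\xi\ne0$. By Dirichlet's theorem for ray classes, there are prime elements $\ell_i\equiv1\pmod N$, coprime to $\xi$ and to one another, which tend to $z$ $p$-adically.

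The operators $T_{\ell_i}=U_{\ell_i}+\Nm\ell_i^{-1}V_{\ell_i}\langle\ell_i\rangle$ on $\cQ_w$ are uniformly bounded. After passing to a subsequence, they converge. For $\ell=\ell_i$ and $\ell'=\ell_{i+1}$ we have
$$\Nm\ell^{-1}(\langle\ell\rangle h)[\xi]=(T_\ell h-T_{\ell'}h)[\ell\xi]+h[\ell\ell'\xi]-h[\ell^2\xi].$$
The right side is in $\cO$ for large $i$. Passing to the limit gives $(\langle z\rangle h)[\xi]\in\cO$.
\end{proof}

\section{Approximation: an application of a theorem of Izumi and Rees}\label{sec-approx}

\subsection{The big Hecke algebra}

\begin{para}\label{quat}
We recall the standard setting; see \cite{Hi}, \cite[\S1]{Ta06} and \cite[\S3]{Pa22}. Let $D/F$ be the quaternion algebra ramified exactly at infinity. Fix a large $n\ge2$. Let $G_i\subset\SL_2(\cO_F\otimes\Z_p)$ be the principal congruence subgroup of level $p^{n+i}$. Then $G=G_0$ is a uniform pro-$p$ group of dimension $3g$.

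Let $\cS$ be the module of continuous $\cO$-valued functions on
$$D^\times\backslash(D\otimes\mathbb A_f)^\times/U^p$$
with the central character corresponding to $\det\rho$. We take $U^p$ sufficiently small, and enlarge $S$ accordingly. Then $\cS\cong\mathcal C(G,\cO)^s$ as a $G$-module, for some $s$.

Let $\cS_w\subset\cS\otimes L$ be the sum of the isotypic components of the representations $\bigotimes_\sigma\mathrm{Sym}^{\nu_\sigma}$ with $\nu_\sigma\equiv k_0\pmod2$ and $\sum\nu_\sigma\le w$. The operators $T_\fl$, $\fl\notin S$, act semisimply on $\cS_w$.

By the Jacquet--Langlands correspondence, the systems of eigenvalues are, with boundedly many exceptions coming from characters, those of regular eigenforms $\pi$ of weight $(\nu+2,k_0)$ with $\det\rho_\pi=\det\rho$. The conductors of these $\pi$ divide a fixed integer $N_0$. By multiplicity one and uniform admissibility, each eigenspace has dimension at most $Cw^g$. We take $N_0$ divisible by all primes in $S$ and by the conductor of $\varepsilon$, and we set $N=N_0^2$ in section \ref{sec-quasi}.
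\end{para}

\begin{lemma}\label{mahler}
The union of the $\cS_w$ is dense in $\cS\otimes L$. If $w\ge Cp^i$, the reduction of $\cS_w\cap\cS$ contains $(\cS/\varpi)^{G_i}$.
\end{lemma}

\begin{proof}
Write an element of $G$ as $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. The functions $(a^2-1)/2p^n$, $ab/p^n$ and $ac/p^n$ give a homeomorphism $x\colon G\to(\cO_F\otimes\Z_p)^3\cong\Z_p^{3g}$. It takes cosets of $G_i$ to residue classes modulo $p^i$. Its coordinates are quadratic polynomials in the matrix entries, even at every $\sigma$.

By Mahler's theorem, the functions $\Nm(a)^{k_0}\binom x\alpha$ form an orthonormal basis of $\mathcal C(G,L)$. They have the required parity and degree $gk_0+2|\alpha|$. Those with all $\alpha_j<p^i$ span the functions on $G/G_i$ modulo $\varpi$.
\end{proof}

\begin{para}
Let $\T$ be the inverse limit of the images of $\cO[T_\fl:\fl\notin S]$ in the endomorphism rings of the $(\cS/p^m)^{G_i}$. It acts faithfully on $\cS$, and it is reduced and $\cO$-flat by Lemma \ref{mahler}. It carries a pseudorepresentation of $\Gal_{F,S}$ with traces $T_\fl$ and determinant $\det\rho$ \cite{Ch}. Thus $\T$ is a finite product of local rings, each a quotient of a universal pseudodeformation ring with that determinant. For $\fn$ prime to $S$, let $T_\fn\in\T$ be the element specializing to $a_{\rho'}(\fn)$ at every point $\rho'$.

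The representation $\rho_0$ is a point of $\T$. Indeed, $\pi_0$ gives a continuous eigenfunction on $D^\times\backslash(D\otimes\mathbb A_f)^\times$. We multiply it by $\chi$ composed with the reduced norm, and take $U^p$ small enough to fix the product.
\end{para}

\subsection{Classical points on a component}

Let $A$ be the quotient of $\T$ by any minimal prime. Let $Y_w$ be the set of homomorphisms $y\colon A\to\Zp$ which occur in $\cS_w\otimes\Qp$ and come from non-dihedral eigenforms. It is stable under $\Gal(\Qp/L)$.

\begin{lemma}\label{count}
For large $w$, we have $|Y_w|\ge C^{-1}w^{2g}$.
\end{lemma}

\begin{proof}
Choose a nonzero $t\in\T$ lying in all the other minimal primes. Any point $y$ with $y(t)\ne0$ factors through $A$.

Divide $t$ by a power of $\varpi$ so that it acts on $\cS$, and acts nontrivially modulo $\varpi$. Its reduction commutes with $G$, so it is a matrix over $\F[[G]]$ with some entry $\lambda\ne0$. Let $I$ be the augmentation ideal and $e$ the $I$-adic order of $\lambda$. The graded ring of $\F[[G]]$ is a polynomial ring in $3g$ variables \cite[Thm.~7.24]{DDMS}. So multiplication by $\lambda$ embeds $\F[[G]]/I^{p^i-e}$ in $\F[[G]]/I^{p^i}$, which is a quotient of $\F[G/G_i]$. Hence $\lambda$ has rank at least $C^{-1}p^{3gi}$ on $\F[G/G_i]$, for large $i$.

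By Lemma \ref{mahler}, $t$ has rank at least $C^{-1}w^{3g}$ on $\cS_w$. It is therefore nonzero at $C^{-1}w^{2g}$ or more systems of eigenvalues. The dihedral ones come from Hecke characters of bounded conductor of finitely many CM fields, so there are at most $Cw^g$ of them.
\end{proof}

The following argument goes back to Shimura and Hida \cite{Hi}.

\begin{lemma}\label{uniform}
There is an integer $e_0$ such that $v(y(t))\ge1$ for all $t\in\fm_A^{e_0}$, all $w$ and all $y\in Y_w$.
\end{lemma}

\begin{proof}
The group $G$ acts trivially modulo $p$ on the standard lattice in $\bigotimes\mathrm{Sym}^{\nu_\sigma}$. So $y$ has an eigenvector of norm $1$ which is $G$-invariant modulo $p$. Hence $y$ maps the annihilator of the finite module $(\cS/p)^G$ into $p\Zp$. The image of this annihilator in $A$ has finite index, so it contains a power of $\fm_A$.
\end{proof}

\subsection{The height of a determinant}

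\begin{para}\label{series}
For $\rho'=\rho$, or $\rho'=\rho_\pi$ with $\pi$ of weight $(k,k_0)$ and conductor dividing $N_0$, put
$$f_{\rho'}=\sum_{\xi\in\cO_F^+,\ \xi\equiv1\ (N_0)}a_{\rho'}(\xi\cO_F)\,q^\xi.$$
We abbreviate $f=f_\rho$ and $f_\pi=f_{\rho_\pi}$. For each prime element $\ell\equiv1\pmod{N_0}$, the Euler product gives
\begin{equation}\label{hecke}
U_\ell f_{\rho'}+\Nm\ell^{k_0-1}V_\ell f_{\rho'}=a_{\rho'}(\ell)f_{\rho'}.
\end{equation}

Let $\mathcal X_w$ be the set of series $\Theta^wf_\pi$, where $\pi$ is regular and non-dihedral, has conductor dividing $N_0$, and has weight $(k,k_0)$ with all $k_\sigma\le w+2$. Then $|\mathcal X_w|\le Cw^{2g}$. We use the following standard facts \cite[\S\S1--2]{Sh}, \cite{Hi}.
\begin{itemize}
\item The series $\Theta^wf_\pi$ is $\theta^{w+(k_0-k)/2}$ applied to a cusp form of weight $k$ for $\Gamma$. So it is quasimodular of parallel weight $k_0+2w$.
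\item Its coefficient at $\xi$ is an algebraic integer of absolute value at most $\Nm\xi^{w+C}$.
\item The set $\mathcal X_w$ is stable under $\Gal(\overline\Q/\Q)$.
\end{itemize}
Taking traces down to $K$, we see that $\mathcal X_w\subset\cQ^{k_0+2w}\otimes_K\overline\Q$.

Suppose that $\pi$ and $\pi'$ have the same eigenvalues in \eqref{hecke}. By Lemma \ref{twist}, they differ by a narrow ray class character modulo $N_0$, and then $f_\pi=f_{\pi'}$. Thus the members of $\mathcal X_w$ are linearly independent, and each comes from boundedly many $\pi$.
\end{para}

\begin{lemma}\label{height}
There is a constant $C_1$ with the following property. For large $w$, put $m=\lceil C_1w\log w\rceil$ and
$$\mathfrak J=\{t\in A: v(y(t))\ge m\text{ for all }y\in Y_w\}.$$
Then $\log|A/\mathfrak J|\ge C^{-1}mw^{2g}$.
\end{lemma}

\begin{proof}
Form the matrix whose rows are the members of $\mathcal X_w$ and whose columns are the $\xi$ with $\Tr\xi\le w^C$. By Proposition \ref{zero}, truncation is injective on $\cQ_{k_0+2w}\otimes\Qp$. So the matrix has a nonzero minor $\Delta$ involving all the rows. The Galois group permutes the rows, so $\Delta^2\in\Z$. The bound on the coefficients then gives
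$$v(\Delta)\le\log|\Delta|/\log p\le Cw^{2g+1}\log w.$$

By Lemma \ref{count}, there are points $y_1,\dots,y_r\in Y_w$ giving distinct rows, with $r\ge C^{-1}w^{2g}$. Expand $\Delta$ along these rows. All entries are integral, and each $\Nm\xi$ is prime to $p$. So there are $\xi_1,\dots,\xi_r$ such that the matrix $M=(y_i(T_{\xi_j}))$ has $v(\det M)\le v(\Delta)$. Choose $C_1$ so that $v(\Delta)\le rm/2$.

Let the columns of $M'$ be a basis of the lattice $\{b\in\cO^r:\sum b_jT_{\xi_j}\in\mathfrak J\}$. All entries of $MM'$ have valuation at least $m$. Hence $v(\det M')\ge rm/2$, and $|A/\mathfrak J|\ge p^{rm/2}$.
\end{proof}

\subsection{Quantitative density}

We use the theorem of Izumi and Rees \cite{Re,HS}: if $v_1,v_2$ are divisorial valuations centered at the maximal ideal of a complete Noetherian local domain, then $v_1\le Cv_2$ on that domain.

\begin{proposition}\label{density}
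We have $\dim A\ge2g+1$. Suppose that equality holds, and let $x\colon A\to\cO$ be any point. If $w$ is large and $t\in A$ vanishes on $Y_w$, then
$$v(x(t))\ge C^{-1}w(\log w)^{1-2g}.$$
\end{proposition}

\begin{proof}
Take $m$ and $\mathfrak J$ as in Lemma \ref{height}. By Lemma \ref{uniform}, $\fm_A^{e_0m}\subset\mathfrak J$. Therefore
$$C^{-1}mw^{2g}\le\log|A/\fm_A^{e_0m}|\le Cm^{\dim A}.$$
Since $mw^{2g}/m^{2g}\to\infty$, we get $\dim A\ge2g+1$.

Suppose that equality holds. Then $A$ is finite over a subring $B=\cO[[Z_1,\dots,Z_{2g}]]$. Let $\ord$ be the $\fm_B$-adic order. We may assume that $t\ne0$. Let $b\in B$ be its norm. Then $b\in tA$, so $bA+\fm_B^{e_0m}A\subset\mathfrak J$. As $B$ is regular of dimension $2g+1$,
$$C^{-1}mw^{2g}\le C\log|B/(b,\fm_B^{e_0m})|\le C\ord(b)\,m^{2g}.$$
Thus $\ord(b)\ge C^{-1}w(\log w)^{1-2g}$.

Extend $\ord$ to an algebraic closure of $\Frac B$. The valuations of the conjugates of $t$ are $v_1(t),\dots,v_d(t)$, where the $v_j$ are the extensions of $\ord$ to $\Frac A$, listed with multiplicity. The $v_j$ are divisorial and centered at $\fm_A$. By the theorem of Izumi and Rees,
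$$\mu:=\min_jv_j(t)\ge C^{-1}\sum_jv_j(t)=C^{-1}\ord(b).$$
The characteristic polynomial $X^d+b_1X^{d-1}+\dots+b_d$ of $t$ has $b_i\in B$ and $\ord(b_i)\ge i\mu$. Hence $v(x(b_i))\ge i\mu\,v(\varpi)$ for all $i$, and $v(x(t))\ge\mu\,v(\varpi)$.
\end{proof}

Bounding the valuation of a determinant by its height is familiar from \cite{BP}. Lower bounds for the dimension of Hecke algebras are usually obtained from the infinite fern \cite{GM}; see \cite{Me} for a different counting method. The next step follows the strategy of B\"ockle, as presented in \cite{Al19}.

\begin{proposition}\label{point}
The representation $\rho$ is a point $x\colon A\to\cO$ of a component $A$ of $\T$ of dimension $2g+1$.
\end{proposition}

\begin{proof}
Let $R$ be the universal pseudodeformation ring of $\bar\rho$ for $\Gal_{F,S}$, with determinant $\det\rho$. Let $\mathfrak q\subset R$ be the prime defined by $\rho_0$, and put $V=\ad^0\rho_0=\ad^0\rho_{\pi_0}$. Since $\rho_0$ is absolutely irreducible, the tangent space of $R_{\mathfrak q}$ is $H^1(\Gal_{F,S},V)$ \cite{Ch}.

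Newton and Thorne \cite{NT} prove that $H^1_f(F,V)=0$ for every regular eigenform without complex multiplication. For $\fl\in S$, local-global compatibility \cite{Ca,Ta89,Sk} and genericity of $\pi_{0,\fl}$ give $H^0(F_\fl,V(1))=0$; see \cite[\S1.1]{Al16}. By local duality and the Euler characteristic formula, $H^1(F_\fl,V)/H^1_f(F_\fl,V)$ is zero if $\fl\nmid p$. If $\fl\mid p$, it has dimension $2[F_\fl:\Q_p]$, because $\pi_0$ is regular. The tangent space therefore has dimension at most $2g$.

Let $A$ be a component of $\T$ through $\rho_0$. It is a quotient of $R$, and $\dim A_{\mathfrak q}=\dim A-1\ge2g$ by Proposition \ref{density}. Hence $R_{\mathfrak q}$ is regular of dimension $2g$, and $A$ is the only component of $R$ through $\rho_0$. So $A$ contains the family connecting $\rho_0$ to $\rho$.
\end{proof}

\begin{proposition}\label{approx}
Let $\eta=1/(6g)$. For every $m\ge1$ there is $f_m\in\Lambda_{Cm^{1+\eta}}$ such that
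$$\langle z\rangle f_m\equiv\Nm(z)^{k_0}f\pmod{p^m}\qquad\text{for all }z\in1+N(\cO_F\otimes\Z_p).$$
In particular, $f_m\equiv f\pmod{p^m}$.
\end{proposition}

\begin{proof}
Take $A$ and $x$ as in Proposition \ref{point}, and $w=\lceil Cm^{1+\eta}\rceil$ with $C$ large. By Proposition \ref{density}, $x$ modulo $p^m$ factors through the image of $A$ in $\prod_{y\in Y_w}\Zp$. This image is a finite free $\cO$-module. We may therefore lift $x$ modulo $p^m$ to an $\cO$-linear form on it, which can be written $\sum_yc_y\,y$ with $c_y\in\Qp$.

Let $f_y$ be the series of the eigenform attached to $y$. Then $h=\sum c_yf_y$ lies in $\cO[[q]]$, and $h\equiv f\pmod{p^m}$. By \ref{series}, $\Theta^wh\in\cQ^{k_0+2w}\otimes L$. Put
$$Q(u)=\sum_{i<m}\binom{-w}{i}(u-1)^i,\qquad f_m=Q(\Theta)\Theta^wh\in\Lambda_{k_0+2w+2m}.$$
The coefficient of $\langle z\rangle f_m$ at $\xi$ is $\Nm(z)^{k_0}Q(u)u^wh[\xi]$, where $u=\Nm(z)^2\Nm(\xi)$. If $h[\xi]\ne0$, then $u\equiv1\pmod p$, and so $Q(u)u^w\equiv1\pmod{p^m}$.
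\end{proof}

\section{Algebraicity: an application of the product formula}\label{sec-alg}

\subsection{The algebraic relation}

\begin{proposition}\label{algebraic}
The series $f$ is algebraic over $\Frac\cR$.
\end{proposition}

\begin{proof}
By Lemma \ref{indep}, we can choose algebraically independent $x_1,\dots,x_{3g}$ among the generators of $\cR$. Let $W$ be a large integer. Consider the $W^{3g+1}$ monomials
$$x_1^{a_1}\cdots x_{3g}^{a_{3g}}f^e,\qquad0\le a_i,e<W.$$
We claim that for every $m\ge W$ they all lie in
\begin{equation}\label{near}
\Lambda_{Cm^{1+\eta}}+p^m\cO[[q]].
\end{equation}
Indeed, Proposition \ref{approx} gives $f=\sum_{i\ge0}p^ih_i$, with $h_0=f_1$ and $h_i=p^{-i}(f_{i+1}-f_i)\in\Lambda_{C(i+1)^{1+\eta}}$. Modulo $p^m$, the power $f^e$ only involves products $h_{i_1}\cdots h_{i_e}$ with $\sum i_j<m$. These lie in $\Lambda_{C(m+e)^{1+\eta}}$. The remaining factor lies in $\Lambda_{CW}$, and the claim follows.

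Put $m_0=\lceil W^{1+1/(6g+4)}\rceil$. For $m=m_0$, the module \eqref{near} has at most $\exp(Cm_0^{3g+3/2})$ classes modulo $p^{m_0}$. For large $W$ this is less than $\exp(W^{3g+2})$. By the pigeonhole principle, there is a nontrivial combination $\Psi$ of the monomials, with integer coefficients of absolute value at most $\exp(W)$, such that $v(\Psi)\ge m_0$. It suffices to show that $\Psi=0$.

Suppose not, and put $m=\lfloor v(\Psi)\rfloor+1$. By \eqref{near}, $\Psi$ is congruent modulo $p^m$ to an element of $\Lambda_{Cm^{1+\eta}}$. Proposition \ref{zero} gives a $\xi$ with $\Tr\xi\le m^C$ and $v(\Psi[\xi])=v(\Psi)$. Thus $\Psi[\xi]$ is a nonzero element of $\cO_K$ whose norm is at least $p^{m-1}$ in absolute value.

On the other hand, each monomial is a product of at most $(3g+1)W$ series. At every complex place, the coefficients of these series with trace at most $m^C$ are bounded by a fixed power of $m$, and so is the number of such coefficients. Hence every conjugate of $\Psi[\xi]$ is at most $m^{CW}$. We obtain $m\le CW\log m$. Since $m\ge W^{1+1/(6g+4)}$, this is impossible for large $W$.
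\end{proof}

\subsection{Homogeneity}

\begin{lemma}\label{homog}
There is a polynomial $P\in\cR[T]$ with $P(f)=0$ and $P'(f)\ne0$, which is homogeneous when $T$ is given the parallel weight $k_0$.
\end{lemma}

\begin{proof}
Take a nontrivial relation $\sum_eb_ef^e=0$ with $b_e\in\cR\cap\cO[[q]]$. Then $\sum b_ef_m^e\equiv0\pmod{p^m}$. Apply $\langle z\rangle$, use Lemma \ref{isometry} and Proposition \ref{approx}, and let $m\to\infty$. We get
$$\sum_e(\langle z\rangle b_e)\Nm(z)^{k_0e}f^e=0$$
for all $z$. The characters $z\mapsto z^k$ are distinct, so each homogeneous component of the relation vanishes. Choose for $P$ a nonzero homogeneous relation of least degree.
\end{proof}

\section{Modularity: an application of the congruence subgroup theorem}\label{sec-mod}

\subsection{Lowering operators}

\begin{para}
The series $f$ converges on $\mathcal H^\Sigma$. Let $\cA$ be the field generated by the meromorphic modular forms of all weights and all congruence levels. Let $\cF$ be the algebraic closure of $\cA(E)$ in the field of meromorphic functions on $\mathcal H^\Sigma$. Then $f\in\cF$.

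By Lemma \ref{indep}, we can define derivations $\partial_\sigma$ and $\delta_\sigma$ of $\cA(E)$ as follows. The first is $\partial/\partial E_\sigma$, which is zero on $\cA$. The second multiplies an element of weight $k$ by $k_\sigma$, where $E_{\sigma'}$ has weight $2$ at $\sigma'$ and $0$ elsewhere. Both extend uniquely to $\cF$. The $\partial_\sigma$ commute with one another, and $[\delta_\sigma,\partial_{\sigma'}]$ is $-2\partial_\sigma$ or $0$ according as $\sigma=\sigma'$ or not. Applying $\delta_\sigma$ to the relation of Lemma \ref{homog} gives
$$\delta_\sigma f=k_0f.$$

We have $\theta_\sigma\varphi_i=\kappa E_\sigma\varphi_i+\varphi_0\theta_\sigma(\varphi_i/\varphi_0)$, so each $\partial_\sigma$ preserves $\cR$. It therefore preserves the field $\Frac\cR[f]$.
\end{para}

\begin{para}\label{commute}
Let $\alpha(\tau)=(a\tau+b)/d$, with $a,b,d\in F$ and $a,d$ totally positive. Pullback by $\alpha$ preserves $\cA$. Writing $u=\alpha^*\varphi_0/\varphi_0$, we find
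$$\alpha^*E_\sigma=\sigma(d/a)\left(E_\sigma+\frac{\theta_\sigma u}{\kappa u}\right)\in\sigma(d/a)E_\sigma+\cA.$$
Hence $\alpha^*$ preserves $\cF$, and $\partial_\sigma\alpha^*=\sigma(d/a)\alpha^*\partial_\sigma$.

On periodic functions, $V_\ell$ is pullback by $\tau\mapsto\ell\tau$, and $U_\ell$ is the average of the pullbacks by $\tau\mapsto(\tau+b)/\ell$ for $b\in\fd^{-1}/\ell\fd^{-1}$. So \eqref{hecke} gives, for all $J\in\Z_{\ge0}^\Sigma$,
\begin{equation}\label{hecke2}
\ell^JU_\ell(\partial^Jf)+\ell^{-J}\Nm\ell^{k_0-1}V_\ell(\partial^Jf)=a_\rho(\ell)\,\partial^Jf.
\end{equation}
\end{para}

\begin{lemma}\label{nilp}
For each $\sigma$, we have $\partial_\sigma^jf=0$ for large $j$.
\end{lemma}

\begin{proof}
Fix one prime element $\ell\equiv1\pmod{N_0}$. Let $K'$ be obtained from $K$ by adjoining the roots of unity of order $\Nm\ell$, and let $\lambda$ be a prime of $K'$ dividing $\sigma(\ell)$. Consider the convergent $q$-series with coefficients in $\cO_{K'}$, whose exponents lie in $\ell^{-1}\cO_F$ and are totally positive or zero. The minimum $v_\lambda$ of the $\lambda$-adic valuations of the coefficients is a valuation on this ring. It extends to the fraction field.

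The function $h=\partial_\sigma^jf$ lies in $\Frac\cR[f]$. Each pullback in the definitions of $U_\ell$ and $V_\ell$ rescales exponents and multiplies coefficients by roots of unity, so it preserves $v_\lambda(h)$. If $h\ne0$, then \eqref{hecke2} implies
$$v_\lambda\bigl(\sigma(\ell)^{-j}\Nm\ell^{k_0-1}\bigr)\ge\min\bigl\{v_\lambda(\sigma(\ell)^j\Nm\ell^{-1}),\ v_\lambda(a_\rho(\ell))\bigr\}.$$
As $j\to\infty$, the left side tends to $-\infty$ and the right side stays bounded below.
\end{proof}

\subsection{Proof of the main theorem}

By Lemma \ref{nilp} and Taylor's formula, $f$ is a finite sum $\sum_Jh_JE^J$, where each $h_J\in\cF$ is killed by all the $\partial_\sigma$. Comparing coefficients in $\delta_\sigma f=k_0f$ gives $\delta_\sigma h_J=(k_0-2J_\sigma)h_J$.

\begin{lemma}\label{cong}
Each $h_J$ transforms with weight $k_0-2J$ under some $\Gamma_1(M)$. If $J$ is maximal with $h_J\ne0$, then $h_J$ is holomorphic.
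\end{lemma}

\begin{proof}
Put $k=k_0-2J$ and $u=h_J^2\prod_\sigma u_\sigma^{-k_\sigma}$, with $u_\sigma$ as in \ref{gens}. All $\partial_\sigma$ and $\delta_\sigma$ kill $u$. They therefore kill the coefficients of its monic minimal polynomial over $\cA(E)$. Such a coefficient lies in $\cA$. Writing it as a quotient of sums of modular forms and comparing weights, we see that it is a modular function.

So $u$ has a finite orbit under a congruence subgroup, and the same holds for $h_J$ under the action of weight $k$. Thus $h_J$ is fixed by a subgroup of finite index in $\Gamma$. Since $F$ is totally real and different from $\Q$, every such subgroup is a congruence subgroup, by Serre's theorem \cite{Se70}. Moreover, $h_J$ is periodic under $\fd^{-1}$, by \ref{commute}. It is therefore fixed by some $\Gamma_1(M)$. We choose one $M$, divisible by $N$, for all $J$.

For $\gamma\in\Gamma_1(M)$ we now have
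$$j_\gamma^{-k_0}f(\gamma\tau)=\sum_Jh_J(\tau)\bigl(E(\tau)+X_\gamma(\tau)\bigr)^J.$$
The left side is holomorphic, and the right side is a polynomial in $X_\gamma$. By (D), near any given point we can solve for its coefficients using finitely many $\gamma$. So these coefficients are holomorphic. For maximal $J$, the coefficient of $X_\gamma^J$ is $h_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $f\ne0$, since $f[1]=1$. Choose $J$ maximal with $h_J\ne0$, and put $k=k_0-2J$ and $h=h_J=\partial^Jf/J!$. By Lemma \ref{cong}, $h$ is a nonzero holomorphic Hilbert modular form of weight $k$ for $\Gamma_1(M)$. By \eqref{hecke2},
$$U_\ell h+\ell^{k-1}V_\ell h=\ell^{(k-k_0)/2}a_\rho(\ell)\,h$$
for all prime elements $\ell\equiv1\pmod M$.

Let $\epsilon\equiv1\pmod M$ be a totally positive unit. Then $f(\epsilon\tau)=f(\tau)$, so \ref{commute} gives $h(\epsilon\tau)=\epsilon^Jh(\tau)=\epsilon^{-k/2}h(\tau)$. Hence $h$, extended by zero, defines an adelic form for the level $\{a\equiv d\equiv1,\ c\equiv0\pmod M\}$; see \cite[\S2]{Sh}. The Hecke operators at the primes $\ell$ above preserve each connected component. In the normalization of weight $(k,k_0)$, they act on this form by $a_\rho(\ell)$.

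Their joint eigenspace is stable under all Hecke operators away from $M$. It therefore contains a Hecke eigenform, which a priori may be cuspidal, Eisenstein or constant. The semisimple Galois representation $\rho'$ of this form has the same traces as $\rho$ at almost all primes split in the narrow ray class field modulo $M$. By Lemma \ref{twist}, $\rho'$ is a twist of $\rho$ by a character of finite order. In particular $\rho'$ is irreducible, so the eigenform is cuspidal. Twisting it back shows that $\rho$ is modular.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{Cases where the hypotheses are known}

\begin{para}
Let $\rho$ be a two-dimensional subquotient of a Tate twist of the cohomology of a smooth projective variety over $F$. If $\rho$ is rational, then it is moderate, by Deligne's theorem. Corollary \ref{lifting} then applies whatever the Hodge numbers and the type of reduction at $p$. In particular, it allows Hodge--Tate weights which coincide at some embeddings and differ at others.
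\end{para}

\begin{para}
For $F=\Q$, pro-modularity of odd irreducible representations is known in many cases. Emerton \cite[Thm.~1.2.3]{Em} treats odd $p$, under a Taylor--Wiles hypothesis and a local condition on $\bar\rho$. Zhang \cite[Thm.~1.1]{Zh} treats odd $p$ and $\bar\rho^{\rm ss}=\bar\chi_1\oplus\bar\chi_2$, when $\bar\chi_1/\bar\chi_2$ is not $\bar\chi_{\rm cyc}^{\pm1}$ at $p$. The preprint \cite{OAI} treats $p=2$ with no residual hypothesis.

Granting these preprints, which are used nowhere else in this paper, Corollary \ref{promod} applies in each case. For instance, every odd, irreducible, moderate $2$-adic representation of $\Gal(\overline\Q/\Q)$ is then modular.
\end{para}

\subsection{What remains open}

The bound on the traces is essential to our proof of Proposition \ref{algebraic}. Unlike the abelian theorem, our result says nothing about rational representations whose traces have arbitrarily large height. We also do not prove that every component of deformation space contains a modular point. Finally, the method needs $q$-expansions determined by Hecke eigenvalues, so it does not reach even representations or higher dimensions.

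\end{document}
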